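# Branching random walk with selection and rare jumps: KPZ fluctuations of a one-dimensional front

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a branching random walk on the line in which only the $N$ right-most particles are kept, and in which each particle produces a uniformly displaced child at rate $\theta/N$. We prove that this front belongs to the Kardar–Parisi–Zhang (KPZ) class, although the model has no transverse direction. On the time scale $\log^{7/4}N$, its position converges to the periodic KPZ fixed point. At all times between $\log N$ and $\log^{7/4}N$ it has Tracy–Widom fluctuations, and in almost all of this range the ancestral lines converge to geodesics of the directed landscape. We also find the first three terms of the speed. Finally, we give a displacement law, independent of $N$, for which the same fluctuations occur along a subsequence.

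**Keywords.** Branching random walk, selection, clonal interference, KPZ universality, Hammersley process, stairs process.

## 1. Introduction

The simplest way to stop a branching random walk from growing is to keep only its $N$ right-most particles. The resulting process, the $N$-BRW, describes a front perturbed by microscopic noise. If position is read as fitness, it also describes a population under selection.

**Light tails.** For light-tailed displacements, Brunet and Derrida [8] and Brunet, Derrida, Mueller and Munier [9] predicted a speed correction of order $\log^{-2}N$, fluctuations on the time scale $\log^3N$, and a Bolthausen–Sznitman genealogy. Bérard and Gouéré [5] proved the speed correction. Berestycki, Berestycki and Schweinsberg [7] obtained the genealogy for branching Brownian motion with absorption. Maillard [15] proved that the position of branching Brownian motion with selection converges to an explicit Lévy process.

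**Large jumps.** One of the open problems in Maillard's thesis [15] is to find branching random walks which behave differently under selection. Subexponential tails are suggested there as a place to look. Bérard and Maillard [6] treated polynomial tails. The time scale is then $\log N$, the limit is a record process called the *stairs process*, and the genealogy is star-shaped [20]. They asked what happens between these two cases. In both of them, the fluctuations are caused by a few exceptional particles.

**The KPZ class.** We exhibit a third behaviour, in which the fluctuations are collective and are those of a growing interface. Two limit objects will appear.

The first is the *directed landscape* $\mathcal L(x,r;y,s)$ of Dauvergne, Ortmann and Virág [11], the scaling limit of planar last passage percolation. The variable $\mathcal L(0,0;0,1)$ has the GUE Tracy–Widom law, and $\mathcal L(0,0;y,1)+y^2$ is the Airy$_2$ process.

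The second is the *periodic KPZ fixed point* $\mathcal H$ with narrow wedge initial condition. Put independent exponential weights of mean one on the cylinder $\mathbb Z^2/(m,-m)\mathbb Z$, and let $G_m(a,b)$ be the largest weight of an up-right path from the origin to $(a,b)$. Then $\mathcal H(y,s)$ is the limit in finite-dimensional distributions, as $m\to\infty$, of
$$\frac{G_m\big(\tfrac12m^{3/2}s+my,\ \tfrac12m^{3/2}s-my\big)-2m^{3/2}s}{2m^{1/2}},\qquad y\in\mathbb R,\ s>0. \tag{1.1}$$
Baik and Liu [4] computed these distributions explicitly, in the equivalent language of the exclusion process on a ring. Aggarwal, Corwin and Schmid [1] constructed the full scaling limit of this model.

### 1.1 Results

Fix $\theta>0$ and start with $N$ particles at the origin. Each particle gives birth at rate $1$ to a *copy*, placed at its own position. It also gives birth at rate $\theta/N$ to a *mutant*, displaced by an independent uniform variable on $(0,1)$. After each birth, a left-most particle is removed. We denote the positions at time $t$ by $X_1(t)\ge\dots\ge X_N(t)$.

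The population thus produces $\theta$ mutants per unit of time, and many of them compete at once. This situation is known as clonal interference [14]. Put
$$L=\log N,\qquad \ell=\sum_{j=2}^N\frac1j,\qquad m=\sqrt{\theta\ell}.$$
Given a scale $R\ge1$ and a point $(y,s)\in\mathbb R\times(0,\infty)$, let $n=\lfloor 2R^3s\rfloor$ and
$$t_R(y,s)=\ell\Big(n+\frac n{2m}+\frac{R^2y}m\Big),\qquad x_R(y,s)=n-\frac n{2m}+\frac{R^2y}m .$$
Fix $\alpha\in(0,1]$ and define
$$h_{N,R}(y,s)=\frac mR\Big(X_{\lceil\alpha N\rceil}\big(t_R(y,s)\big)-x_R(y,s)\Big).$$
Both $y$ and $s$ only serve to specify the time of observation. The variable $s$ counts periods of length about $\log N$, and $y$ is the phase within a period. Our main theorem is the following.

**Theorem 1.1.** *Let $R=\sqrt m$. As $N\to\infty$, the finite-dimensional distributions of $h_{N,R}$ converge to those of $\mathcal H$.*

The time scale is therefore $2\theta^{3/4}\log^{7/4}N$, and the fluctuations have size $(\theta\log N)^{-1/4}$. At earlier times the periodicity is not yet felt.

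**Theorem 1.2.** *Let $R\to\infty$ with $R^2=o(m)$. Then the finite-dimensional distributions of $h_{N,R}$ converge to those of $\mathcal L(0,0;\cdot,\cdot)$. In particular, for integers $1\ll n\ll\log^{3/4}N$,*
$$\frac{m}{(n/2)^{1/3}}\Big(X_{\lceil\alpha N\rceil}\Big(n\ell+\frac{n\ell}{2m}\Big)-n+\frac n{2m}\Big)$$
*converges in law to the GUE Tracy–Widom distribution.*

The next result concerns infinite times. Here $I_0,I_1$ are the modified Bessel functions and $\gamma_E$ is Euler's constant.

**Theorem 1.3.** *There is a constant $v_N$ such that $X_j(t)/t\to v_N$ almost surely for every $j$. It satisfies*
$$v_N=\frac1\ell\Big(1-\frac{I_1(2m)}{m\,I_0(2m)}\Big)+O(L^{-2-1/25})=\frac1L-\frac1{\sqrt\theta\,L^{3/2}}+\frac{1-\gamma_E+\frac1{4\theta}}{L^2}+O(L^{-2-1/25}).$$

Now choose a particle uniformly at time $t_R(y,s)$. Let $t_1<t_2<\cdots$ be the birth times of the mutants on its ancestral line. Define a path $\Gamma_{y,s}$ on $[0,s]$ by $\Gamma_{y,s}(0)=0$ and
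$$\Gamma_{y,s}\Big(\frac k{2R^3}\Big)=\frac m{R^2}\Big(\frac{t_k}\ell-(k-1)-\frac k{2m}\Big),$$
interpolated linearly and kept constant after the last mutation.

**Theorem 1.4.** *Let $R\to\infty$ with $R^2\log L=o(m)$. With probability tending to one, the chosen particle carries exactly $\lfloor2R^3s\rfloor$ mutations. The path $\Gamma_{y,s}$ converges in law, for the uniform norm, to the geodesic of $\mathcal L$ from $(0,0)$ to $(y,s)$. This holds jointly for finitely many points $(y,s)$, and jointly with the convergence in Theorem 1.2.*

Finally we consider other displacement laws. The $N$-BRW *with birth measure* $\Lambda$ is the process in which each particle produces children with displacement in $dx$ at rate $\Lambda(dx)$.

**Theorem 1.5.**

*(a) Replace the uniform law by any law on $(0,1]$ which has a Lipschitz density $f$ near $1$ with $f(1)>0$. Replace the rate $\theta/N$ by $\theta/(f(1)N)$. Then Theorem 1.2 holds whenever $R\to\infty$ and $R^5=o(m)$.*

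*(b) There are a finite measure $\Lambda$ on $[0,\infty)$ with $\Lambda((x,\infty))=O(e^{-x^{1/4}})$, integers $N_k\to\infty$ and constants $c_k,w_k$ with the following property. For the $N_k$-BRW with birth measure $\Lambda$, the positions $X_j(t/c_k)/w_k$ satisfy Theorems 1.1 and 1.2 with $\theta=1$.*

To our knowledge, no KPZ limit was previously known for an $N$-BRW. Fronts related to *mean-field* last passage percolation were studied in [10], and their limits are stable processes. Otwinowski and Krug [18] found KPZ statistics for clonal interference in a spatial habitat, where the habitat supplies the transverse direction. Closest in spirit is the physics of delay equations, where the phase within a delay is treated as a space variable. Pazó and López [19] observed KPZ scaling in that setting.

### 1.2 Heuristic ideas and overview of the proof

A mutant founds a *clone*, consisting of itself and its successive copies. The clone needs a time close to $\ell$ to fill the population, and until then it is too small to produce mutants. The front is therefore driven by its own position a time $\ell$ earlier. This is the mechanism behind the stairs process of [6].

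Now wind the time axis around a cylinder of circumference $\ell$. Successive turns of the trajectory become successive states of an interface. In Section 2 we show that for uniform jumps this interface is exactly Hammersley's process [2], or polynuclear growth [21], on a ring of length $m$. Such a ring relaxes after $m^{3/2}$ turns, which explains the exponent $7/4$.

In the true system the delay is random, with errors of order one at each turn. Over $m^{3/2}$ turns these may add up to $L^{3/4}$, which is exactly the size of the fluctuations of the passage times. We must therefore find the effective delay up to $o(1)$, although selection favours lucky clones and several clones may grow together.

This is done in Section 3. Treating space as time, in the spirit of Neveu [17], we bound the passage times of the $N$-BRW by the free energy of a directed polymer. We then show that the entropy per step of this polymer tends to zero.

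In Section 4 we transfer the periodic limit from exponential to Poissonian last passage percolation, by a Lindeberg argument in which the cylinder is cut at a random place. Sections 5 and 6 contain the proofs of the theorems.

### 1.3 Open problems

Theorem 1.1 is proved only for uniform jumps, and Theorem 1.5(b) only along a subsequence. For regular tails such as $e^{-x^\beta}$ with $\beta<1$, the same heuristics lead to a growth model on a cylinder which does not seem to be solvable. We expect KPZ behaviour there as well, but we do not prove it.

Theorem 1.4 stops short of the time $\log^{7/4}N$ by a factor $(\log\log N)^{3/2}$. We conjecture that in equilibrium the most recent common ancestor of the whole population has an age of order $\log^{7/4}N$.

### 1.4 Notation guide

| Symbol | Meaning | Section |
|---|---|---|
| $S$, $\sigma(x)$ | Stairs process and its passage times | 2 |
| $\Psi$, $U(\pi)$ | Poisson process of heights and lags, cost of a chain | 2.1 |
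| $G^\circ$ | Longest increasing sequence in a periodic Poisson process | 2.2 |
| $T_j(x)$ | First time at which $X_j\ge x$ | 3 |
| $d$, $d^\circ$, $D$ | Rescaled passage values: planar, periodic, on the cylinder | 4 |

The letter $C$ denotes a constant which does not depend on $N$ or $x$ and may change from line to line. We always assume that $N$ is large.

## 2. The stairs process

In this section $\theta,\ell>0$ are arbitrary and $m=\sqrt{\theta\ell}$. Take a Poisson process of times of rate $\theta$, each carrying an independent uniform mark $\xi\in(0,1)$. Following [6], the *stairs process with parameters* $(\theta,\ell)$ is
$$S(t)=\max\Big\{\sum_i\xi_i:\ 0<t_1<\dots<t_n\le t,\ \ t_{i+1}-t_i>\ell\Big\}, \tag{2.1}$$
with $S(t)=0$ for $t\le0$. At a time $t>0$ it jumps to a height in $dy$ at rate
$$\theta\,\mathbf 1\{S(t-)<y\le S((t-\ell)-)+1\}\,dy, \tag{2.2}$$
and these rates determine its law. Put $\sigma(x)=\ell+\inf\{t:S(t)\ge x\}$ for $x>0$, and $\sigma(x)=0$ for $x\le0$. We give two further constructions of this process.

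### 2.1 Chains

Let $\Psi$ be a Poisson process of intensity $\theta$ on $(0,\infty)^2$. An atom $(y,u)$ has *height* $y$ and *lag* $u$. An *$x$-chain* is a sequence $\pi$ of distinct atoms $(y_i,u_i)_{i\le n}$ such that $y_1\le1$, $y_{i+1}\le y_i+1$ and $y_n\ge x$. Its length is $n(\pi)=n$ and its cost is $U(\pi)=\sum_i(\ell+u_i)$. Note that
$$0\le1-y_1\le2-y_2\le\dots\le n-y_n\le n-x. \tag{2.3}$$
A chain is *increasing* if its heights are. Keeping only the atoms of record height turns any $x$-chain into an increasing $x$-chain.

**Lemma 2.1.** *The stairs process can be constructed from $\Psi$ so that, for all $x>0$, $\sigma(x)$ is the minimal cost of an $x$-chain.*

*Proof.* Let the atom $(y,u)$ appear at time $\sigma(y-1)+u$, and let $S(t)$ be the greatest height that has appeared by time $t$. This defines $S$ successively on intervals of length $\ell$. The lags at height $y$ are revealed at unit speed from the stopping time $\sigma(y-1)$ on. Hence atoms appear at rate $\theta\mathbf 1\{\sigma(y-1)<t\}\,dy$, which gives (2.2). By construction,
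$$\sigma(x)=\min\{\sigma(y-1)+u+\ell:\ (y,u)\in\Psi,\ y\ge x\}.$$
Iterating this identity proves the lemma. ∎

### 2.2 Winding on a cylinder

A *periodic Poisson process* with period $p\in\mathbb R^2$ is the lift to the plane of a Poisson process on $\mathbb R^2/p\mathbb Z$.

**Lemma 2.2.** *Let $\zeta\le\infty$ be a stopping time. Let $g$ be a predictable process with $g(t)\le g(t-\ell)+1$ for $0<t\le\zeta$, and put*
$$A=\{(t,y):\ 0<t\le\zeta,\ \ g(t)<y\le g(t-\ell)+1\}.$$
*Let $\mathcal N$ be a point process whose compensator is at most $\theta\mathbf 1_A\,dt\,dy$. Then, on an enlarged probability space, $\mathcal N$ is contained in a periodic Poisson process $\Pi$ of intensity $\theta$ and period $(\ell,1)$. If the compensator equals $\theta\mathbf 1_A\,dt\,dy$, then $\Pi\cap A=\mathcal N$.*

*Proof.* The set $A$ projects injectively to the cylinder. Indeed, if $(t,y)$ and $(t+k\ell,y+k)$ were both in $A$ with $k\ge1$, we would have
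$$y+k\le g(t+(k-1)\ell)+1\le g(t)+k<y+k.$$
By adding points, we may assume that the compensator equals $\theta\mathbf 1_A\,dt\,dy$. Project $\mathcal N$ to the cylinder. Outside the projection of $A$, add the points of an independent Poisson process of intensity $\theta$. Call the result $\Pi$.

Let $f\ge0$ have compact support on the cylinder. The variable $\exp\big(-\sum_{\mathcal N}f+\theta\int_A(1-e^{-f})\big)$ is the terminal value of an exponential martingale. This martingale is bounded, by injectivity, so the variable has mean one. Integrating out the independent Poisson process gives $\mathbf E\,e^{-\sum_\Pi f}=\exp\big(-\theta\int(1-e^{-f})\big)$, where the integral is over the whole cylinder. ∎

Consider a periodic Poisson process of intensity $1$ and period $(m,-m)$. Let $G^\circ(a,b)$ be the largest number of its points on an increasing path from $(0,0)$ to $(a,b)$. We set $G^\circ(a,b)=-\infty$ unless $a,b\ge0$.

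**Proposition 2.3.** *The stairs process can be coupled with $G^\circ$ so that, for all $x>0$ and $t>0$,*
$$\sigma(x)\le t\iff G^\circ\big(m(t/\ell-n),\,m(n-x)\big)\ge n\ \text{ for some }n\in\mathbb Z. \tag{2.4}$$

*Proof.* Apply Lemma 2.2 to the jumps of $S$, with $g(t)=S(t-)$ and $\zeta=\infty$. We claim that $S(t-\ell)\ge x$ if and only if there are points $(t_i,y_i)_{i\le n}$ of $\Pi$ with
$$t_1>0,\quad y_1\le1,\qquad t_{i+1}>t_i+\ell,\quad y_{i+1}\le y_i+1,\qquad t_n\le t-\ell,\quad y_n\ge x. \tag{2.5}$$
If $S(t-\ell)\ge x$, such points are found by tracing the jumps of $S$ backwards. Conversely, given (2.5), induction shows that $S(t_i)\ge y_i$. Indeed, the point $(t_i,y_i)$ either satisfies $y_i\le S(t_i-)$, or it lies in $A$ and is then a jump of $S$.

The map $(t,y)\mapsto(mt/\ell,\,m(1-y))$ has Jacobian $\theta$. It sends $\Pi$ to a periodic Poisson process $\omega$ of intensity $1$ and period $(m,-m)$. By periodicity, $(t_i,y_i)\in\Pi$ if and only if
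$$p_i=\big(m(t_i/\ell-i+1),\ m(i-y_i)\big)\in\omega. \tag{2.6}$$
Now (2.5) says exactly that $p_1,\dots,p_n$ is an increasing sequence between $(0,0)$ and $(m(t/\ell-n),m(n-x))$. ∎

### 2.3 Stationary states and the speed

Use the coordinates $z=(a-b)/2$ and $\tau=(a+b)/2$. Then $\omega$ has intensity $2$ and period $m$ in $z$, and increasing paths are graphs of $1$-Lipschitz functions of $\tau$.

Given an initial height function, let $H(z,\tau)$ be the maximum, over paths ending at $(z,\tau)$, of the initial height plus the number of points collected. This is polynuclear growth [21]. Up-steps move left and down-steps move right at unit speed. They annihilate on meeting, and pairs are created at rate $2\,dz$.

Suppose that $H(z-m,0)=H(z,0)+q$, where $q\in\{0,1\}$. The following stationary states go back to Gates and Westcott [13].

**Lemma 2.4.** *Choose $k\ge0$ with probability $m^{2k+q}/\big(k!\,(k+q)!\,I_q(2m)\big)$. Place $k$ up-steps and $k+q$ down-steps independently and uniformly on $\mathbb R/m\mathbb Z$. This law is stationary.*

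*Proof.* The law has the same constant density, with respect to Lebesgue measure on unlabelled configurations, for every $k$. The motion of the steps preserves this density, so it remains to balance the boundary fluxes. A configuration loses mass at rate $2m$ by creations. It gains mass from annihilations, which occur at relative speed $2$ anywhere on the circle, hence also at rate $2m$. Finally, creation feeds the configurations with a newborn pair at rate $2$, and the motion empties them at relative speed $2$. ∎

**Proposition 2.5.** *Let $v^*=\ell^{-1}\big(1-I_1(2m)/(mI_0(2m))\big)$. Then for all $x>0$,*
$$\frac x{v^*}\le\mathbf E\,\sigma(x)\le\frac{x+1}{v^*}+\ell .$$

*Proof.* Take $q=1$. In the stationary state, the mean growth rate of $H(0,\tau)$ is the density of steps. This equals
$$\rho=\frac{\mathbf E[2k+1]}m=\frac{2I_1'(2m)}{I_1(2m)}=\frac{2I_0(2m)}{I_1(2m)}-\frac1m .$$
By the ergodic theorem, $H(0,\tau)/\tau$ converges to a limit of mean $\rho$. The evolution is a contraction for the uniform norm. So the limit depends neither on the initial state nor on any initial portion of $\omega$, and it equals $\rho$ almost surely. Since $H(0,\tau-m)\le H(z,\tau)\le H(0,\tau+m)$ for $|z|\le m$, we get
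$$H(z,\tau)=\rho\tau-z/m+o(\tau)\quad\text{uniformly in }z.$$

This applies to $H(z,\tau)=\max_n[G^\circ(\tau+z-nm,\tau-z+nm)-n]$, which is finite for $\tau\ge m$. By (2.4), $\sigma(x)\le t$ if and only if $H\ge0$ at $z=m(t/\ell+x)/2$, $\tau=m(t/\ell-x)/2$. Hence
$$\frac{x}{\sigma(x)}\to\frac1\ell\cdot\frac{\rho m-1}{\rho m+1}=v^*\quad\text{almost surely.}$$

By (2.1), after time $\sigma(x)$ the process lies above $x$ plus an independent copy of $S$. After time $\sigma(x)-\ell$ it lies below $x+1$ plus an independent copy. Iteration and the law of large numbers give $x/\mathbf E\sigma(x)\le v^*\le(x+1)/(\mathbf E\sigma(x)-\ell)$. ∎

## 3. Coupling the $N$-BRW with the stairs process

We return to the parameters of Section 1.1. Let $T_j(x)=\inf\{t\ge0:X_j(t)\ge x\}$. This section is devoted to the following estimate.

**Proposition 3.1.** *The $N$-BRW and the stairs process can be coupled so that, for $1\le x\le L^2$ and $\alpha N\le j\le N$,*
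$$\mathbf E\,|T_j(x)-\sigma(x)|\le C\big(xL^{-1/25}+L^{1/4}\big).$$

### 3.1 Definition of the coupling

Construct $\sigma$ from $\Psi$ as in Lemma 2.1. Give each atom $a=(y,u)$ two independent marks: a rank $J$, uniform on $\{1,\dots,N\}$, and a Yule tree of rate one, whose size at time $t$ is $Y(t)$.

The atom *rings* at time
$$t_a=T_J(y-1)+u .$$
If $X_J(t_a-)<y$, then the particle of rank $J$ gives birth to a mutant at $y$, whose clone grows according to the Yule tree. Otherwise nothing happens. The population consists of the $N$ right-most among the initial particles and the members of all clones.

Atoms of rank $j$ and height in $dy$ ring at rate $(\theta/N)\,dy$ once $y\le X_j(t)+1$. Thus mutants are born at the correct rates. Removed particles go on producing copies in this construction, but this does not affect the $N$ right-most positions. We have therefore constructed the $N$-BRW.

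Fix $1\le x\le L^2$ and put $U_0=(x+1)(\ell+L^{2/3})$, so that $U_0\le L^4$. We first check that
$$\mathbf E(\sigma(x)-U_0)_+\le1. \tag{3.1}$$
Let $\varepsilon=L^{-1/2}$ and $n_0=\lceil x/(1-\varepsilon)\rceil$. For $i\le n_0$, take the atom of smallest lag among those with height in $(i(1-\varepsilon),\,i(1-\varepsilon)+\varepsilon]$. These atoms form an $x$-chain, and their lags are exponential with mean $\sqrt L/\theta$. Since $U_0\ge n_0(\ell+L^{2/3}/2)$, (3.1) follows.

### 3.2 The upper bound

**Lemma 3.2.** $\mathbf E(T_N(x)-\sigma(x))_+\le C\sqrt x$.

*Proof.* Condition on $\Psi$ and on the ranks. Let $(y_i,u_i,J_i)_{i\le n}$ be the $x$-chain of minimal cost, and set $J_{n+1}=N$.

We define stopping times $s_i$ such that the $i$-th atom has rung by time $s_i$, starting with $s_1=u_1$. At time $s_i$ there is a particle in $[y_i,\infty)$, whether or not the atom produced a mutant. Tag such a particle. Let $\Theta_i$ be the time it takes until this particle and its subsequent copies number $J_{i+1}$. Then $T_{J_{i+1}}(y_i)\le s_i+\Theta_i$. As $y_{i+1}-1\le y_i$, we may take $s_{i+1}=s_i+\Theta_i+u_{i+1}$. This yields
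$$T_N(x)\le\sigma(x)+\sum_{i\le n}(\Theta_i-\ell).$$

The chain depends only on $\Psi$. Given $\Psi$, the $\Theta_i$ are therefore independent and distributed as $\sum_{k<J_{i+1}}E_k/k$, with standard exponential variables $E_k$. Their variances are bounded. For $i<n$ the mean is $\sum_{k<N}(1-k/N)/k=\ell$, and for $i=n$ it is at most $\ell+1$. Finally $\mathbf En\le\mathbf E\sigma(x)/\ell\le Cx$ by (3.1). ∎

### 3.3 A polymer bound

Let $k_0=\lceil N^{1/4}\rceil$. To each atom attach the variable
$$W=(1+N^{-1/5})\sup\{e^{-t}Y(t):\ Y(t)\ge k_0\},$$
and define
$$Q=\sum_{x\text{-chains}}\ \prod_i\frac{W_i}{J_i}e^{-u_i}.$$
Let $\mathcal G$ be the event that at most $L^5$ mutants are born up to time $L^4$, and that all their parents have rank at least $\sqrt N$. Mutants are born at total rate $\theta$ to parents of uniform rank, so $\mathbf P(\mathcal G^c)\le N^{-1/3}$.

**Lemma 3.3.** *On $\mathcal G\cap\{T_j(x)\le L^4\}$ we have $e^{-T_j(x)}\le Q/\alpha$.*

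*Proof.* Let $z>0$ and $i\ge\sqrt N$, and suppose that $T=T_i(z)\le L^4$. At time $T$ the clones in $[z,\infty)$ have at least $i$ members. Clones of size less than $k_0$ contribute at most $k_0L^5$ of them. Since $i-k_0L^5\ge i/(1+N^{-1/5})$, we obtain
$$e^{-T_i(z)}\le\frac1i\sum_aW_ae^{-t_a}=\frac1i\sum_aW_ae^{-u_a}\,e^{-T_{J_a}(y_a-1)}.$$
The sum is over the atoms with $y_a\ge z$ which have produced a mutant by time $T$.

Start from $(i,z)=(j,x)$ and iterate until $y_a\le1$. The ringing times decrease strictly, so no atom is repeated and every term corresponds to an $x$-chain. Each term equals $J_1/j\le1/\alpha$ times the corresponding term of $Q$. ∎

We remove the marks by a fractional moment. From now on $\beta=L^{-1/20}$.

**Lemma 3.4.** $\mathbf E(W/J)^\beta\le e^{-\beta\ell+3\beta^2}$.

*Proof.* Let $\tau$ be the time at which $Y$ reaches $k_0$. The process $e^{-t}Y(\tau+t)/k_0$ is a martingale independent of $\tau$, with mean one and variance at most $1/k_0$. By Doob's inequality its supremum has mean at most $1+2k_0^{-1/2}$. Moreover,
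$$\mathbf E(k_0e^{-\tau})^\beta=k_0^\beta\prod_{i<k_0}(1+\beta/i)^{-1}\le\exp\big(-\beta\gamma_E+\beta^2+O(1/k_0)\big).$$
Finally $\mathbf EJ^{-\beta}\le N^{-\beta}/(1-\beta)\le\exp(-\beta L+\beta+\beta^2)$. The lemma follows, because $\ell=L+\gamma_E-1+O(1/N)$. ∎

Since $v\mapsto v^\beta$ is subadditive and the atoms of a chain are distinct,
$$\mathbf E[Q^\beta\mid\Psi]\le Z:=\sum_{x\text{-chains}}e^{-\beta U(\pi)+3\beta^2n(\pi)}. \tag{3.2}$$
Put $\bar n=(x+1)(1+L^{-1/4})$ and $\Delta=\bar n-x$. Let $\mathcal C$ consist of the increasing $x$-chains of length at most $\bar n$, together with the empty chain, to which we give the cost $U_0$. Define $\Xi=\sum_{\pi\in\mathcal C}e^{-\beta U(\pi)}$.

**Lemma 3.5.** *With probability at least $1-4e^{-\sqrt L}$ we have $Z\le2e^{3\beta^2\bar n}\,\Xi$.*

*Proof.* By (2.3), the heights of an $x$-chain of length $n$ range over a set of volume at most $n^n/n!\le e^n$. By Mecke's formula, the chains of length greater than $\bar n$ contribute to $\mathbf EZ$ at most
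$$\sum_{n>\bar n}\big(e\theta\beta^{-1}e^{-\beta\ell+3\beta^2}\big)^n\le2e^{-\bar n(\beta\ell-\log L)}\le2e^{-\beta U_0-\sqrt L}.$$
So they contribute at most $e^{-\beta U_0}$ to $Z$, except with probability $2e^{-\sqrt L}$.

Any other chain is obtained from a non-empty chain in $\mathcal C$ by inserting atoms of height at most $\bar n$, each at one of at most $\bar n$ places. Summing over the insertions multiplies the weight $e^{-\beta U}$ by at most $\sum_{r\ge0}\lambda^r$, where
$$\lambda=\bar n\,e^{-\beta\ell}\sum_{a:\,y_a\le\bar n}e^{-\beta u_a}.$$
Since $\mathbf E\lambda=\theta\bar n^2\beta^{-1}e^{-\beta\ell}\le e^{-\sqrt L}$, we have $\lambda\le1/2$ except with probability $2e^{-\sqrt L}$. ∎

### 3.4 The entropy of the polymer

Let $\mathcal E$ be the entropy of the probability measure $e^{-\beta U(\pi)}/\Xi$ on $\mathcal C$. An entropy is at least minus the logarithm of the largest probability. Hence
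$$\log\Xi\le-\beta\,(\sigma(x)\wedge U_0)+\mathcal E. \tag{3.3}$$

The next lemma is the key step. As in the isolation lemma of [16], we vary the lag of one atom while keeping all others fixed. This bounds the entropy by the number of atoms of small lag on the chain, and there are few of those.

**Lemma 3.6.** $\mathbf E\,\mathcal E\le C\log L\,\sqrt{\bar n\Delta/\beta}$.

*Proof.* Let $q_a$ be the probability that the random chain contains the atom $a$. Let $\psi(q)=-q\log q-(1-q)\log(1-q)$. A chain in $\mathcal C$ is determined by its set of atoms, so $\mathcal E\le\sum_a\psi(q_a)$.

Add an atom $(y,u)$ to $\Psi$. The probability that it is used has the form
$$q(u)=\frac{ce^{-\beta u}}{1+ce^{-\beta u}},$$
where $c$ depends only on $y$ and $\Psi$. Write $q_0=q(0)$. As $q'=-\beta q(1-q)$,
$$\int_0^\infty\psi(q(u))\,du=\frac1\beta\int_0^{q_0}\frac{\psi(q)}{q(1-q)}\,dq\le\frac C\beta\,q_0\log\frac e{q_0}\le\frac C\beta\big(q_0\log L+L^{-3}\big).$$
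On the other hand, $q_0/\beta\le e\int_0^{1/\beta}q(u)\,du$. We integrate over $y\le\bar n$ and apply Mecke's formula to both sides. This gives
$$\mathbf E\,\mathcal E\le C\log L\ \mathbf E\sum_{a:\,u_a\le1/\beta}q_a+C\le C\log L\ \mathbf E\,\mathcal K+C,$$
where $\mathcal K$ is the largest number of atoms of lag at most $1/\beta$ on a chain in $\mathcal C$.

Suppose that $\mathcal K\ge k$. By (2.3), there are $k$ indices $i\le\bar n$ and $k$ distinct atoms of lag at most $1/\beta$ for which the numbers $i-y_i$ are non-decreasing and lie in $[0,\Delta]$. A first moment bound yields
$$\mathbf P(\mathcal K\ge k)\le\frac{\bar n^k}{k!}\cdot\frac{(\theta\Delta/\beta)^k}{k!}\le\Big(\frac{e^2\theta\bar n\Delta}{\beta k^2}\Big)^k.$$
Hence $\mathbf E\mathcal K\le C\sqrt{\bar n\Delta/\beta}$. ∎

*Proof of Proposition 3.1.* Suppose that $\mathcal G$ and the event of Lemma 3.5 hold, and that $T_j(x)\le U_0$. Lemma 3.3 and (3.3) then give
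$$\beta\big(\sigma(x)\wedge U_0-T_j(x)\big)\le C+\log(Q^\beta/Z)+3\beta^2\bar n+\mathcal E .$$
By (3.2), $\mathbf E\log_+(Q^\beta/Z)\le1$. The exceptional events contribute $o(1)$ to $\mathbf E(\sigma(x)\wedge U_0-T_j(x))_+$, because $U_0\le L^4$. With (3.1) and Lemma 3.6 we get
$$\mathbf E(\sigma(x)-T_j(x))_+\le C\big(\beta x+\beta^{-3/2}\log L\,\sqrt{\bar n\Delta}\big)\le C\log L\,\big(xL^{-1/20}+L^{3/40}\sqrt x\big).$$
Since $L^{1/10}\sqrt x\le xL^{-1/25}+L^{1/4}$, this is of the required order. Lemma 3.2 bounds the positive part of $T_j(x)-\sigma(x)$, because $T_j\le T_N$. ∎

## 4. Last passage percolation on a cylinder

### 4.1 Definitions

In this section $m\to\infty$ is a free parameter. We treat two environments $\omega$ together. The first is a Poisson process of intensity one, for which we set $c_0=1$. The second consists of exponential weights on $\mathbb Z^2$, for which we set $c_0=2$ and take $m$ to be an integer.

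We identify $(x,s)$ with the point $(m^{3/2}s/c_0+mx,\ m^{3/2}s/c_0-mx)$. An increasing curve $\gamma$ from $(x,s)$ to $(y,t)$, with its starting point excluded, has *weight*
$$\frac{\omega(\gamma)-2m^{3/2}(t-s)}{c_0\sqrt m}.$$
Weights add up under concatenation.

Let $d(x,s;y,t)$ be the largest weight of such a curve in the planar environment. Let $d^\circ(x,s;y,t)$ be the largest weight in the environment of period $(m,-m)$, which has period $1$ in the variable $x$. On any strip $\{c\le x<c+1\}$ the two environments have the same law. The passage values on the cylinder are
$$D(x,s;y,t)=\max_{k\in\mathbb Z}d^\circ(x,s;y+k,t).$$

We rely on the following result. The one-point convergence in the Poisson case is due to Baik, Deift and Johansson [3].

**Fact 4.1** ([12, Theorem 1.7], [11]). *In both models, $d$ converges in law to the continuous field $\mathcal L$, uniformly on compact subsets of $\{s<t\}$. The law of $\mathcal L$ is invariant under translations. Between two given points there is almost surely a unique geodesic, which is a continuous path. On any bounded set,*
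$$\Big|\mathcal L(x,s;y,t)+\frac{(x-y)^2}{t-s}\Big|\le\mathcal X\,(t-s)^{1/3}\log^{4/3}\Big(2+\frac1{t-s}\Big),$$
*where $\mathbf P(\mathcal X>v)\le Ce^{-v^{3/2}/C}$* [11, Corollary 10.7].

Our aim is the following proposition. For the exponential model, $D(0,0;y,s)$ is the quantity in (1.1), and its convergence is known [1, 4].

**Proposition 4.2.** *The finite-dimensional distributions of $D(0,0;\cdot,\cdot)$ converge to the same limit $\mathcal H$ in both models.*

### 4.2 Preparatory lemmas

For small $\delta>0$ put
$$\kappa=\delta^{1/7},\qquad\eta=\delta^{1/3},\qquad M=\tfrac14\delta^{-1/3}.$$
Call an event *likely* if the limit superior, as $m\to\infty$, of the probability of its complement is $o(\delta)$. In the next lemma this bound is uniform in $r$.

**Lemma 4.3.** *Fix $r\ge0$ and $c\in[-1,1]$. Couple the planar and the periodic environment so that they agree on $\{c\le x<c+1\}$. The following events are likely.*

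*(a) In the periodic environment, every curve within the time interval $[r,r+\delta]$ has weight at most $\kappa$. If it reaches distance $k\eta$ from its starting position, for an integer $k\ge1$, its weight is at most $-kM$.*

*(b) For $|x-y|\le\eta/4$ and $r+\delta/2\le t\le r+\delta$, we have $d^\circ(x,r;y,t)\ge-\kappa-2(x-y)^2/\delta$.*

*(c) For $c+\eta<x<c+1-\eta$, $|x-y|\le\eta$ and $r\le t\le r+\delta$, we have $d^\circ(x,r;y,t)\vee(-M)=d(x,r;y,t)\vee(-M)$.*

*Proof.* By Fact 4.1, it is likely that
$$\Big|d(x,s;y,t)+\frac{(x-y)^2}{t-s}\Big|\le\frac\kappa2 \tag{4.1}$$
for all $x,y\in[-3,3]$ and all $s,t\in[r-\delta,r+\delta]$ with $t-s\ge\delta/2$. Concatenation gives
$$d(x,s;y,t)\le d(x,s-\delta;y,t)-d(x,s-\delta;x,s). \tag{4.2}$$
Hence (4.1) implies, for the same $x,y$ and all $r\le s\le t\le r+\delta$,
$$d(x,s;y,t)\le\kappa-\frac{(x-y)^2}{2\delta}. \tag{4.3}$$

Consider the four strips of width one centred at $0,\frac14,\frac12,\frac34$. Extend the periodic environment on each of them to a planar one. Assume (4.1) for these four environments and for the one in the statement.

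Cut a curve each time it has moved by $\eta$ since the previous cut. Up to an integer shift, each piece lies in one of the four strips. By (4.3), a complete piece has weight at most $\kappa-2M$, and the last piece has weight at most $\kappa$. This proves (a).

For (c), a curve which reaches $x\pm\eta$ has weight at most $-M$ in both environments, by (a) and (4.3). All other curves have the same weight in both. Finally, (b) follows from (4.1) and from (c) applied to the four strips, since its right-hand side exceeds $-M$. ∎

**Lemma 4.4.** *Let $0<t_0<t_1$. The variable $\sup\{d^\circ(x,0;y,t)+|x-y|:\ x,y\in\mathbb R,\ t\le t_1\}$ is bounded in probability as $m\to\infty$. The function $D(\cdot,0;\cdot,\cdot)$ is bounded and asymptotically equicontinuous, in probability, on $\mathbb R^2\times[t_0,t_1]$.*

*Proof.* Let $\epsilon>0$. Choose $\delta$ so small that (a) and (b) hold for all multiples $r\le t_1$ of $\delta/2$, with asymptotic probability at least $1-\epsilon$. Summing (a) over time intervals gives the first claim, because $M/\eta\ge1$.

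By (b), a curve can move a distance $\eta/4$ in each time $\delta/2$ at a bounded cost. As $\eta/\delta$ is large, it can reach any point of the circle in time $t_0/2$. So there is a constant $B$ such that $|D(\cdot,r;\cdot,t)|\le B$ for all $t-r\in[t_0/2,t_1]$, with asymptotic probability at least $1-\epsilon$. This holds for every fixed $r$, with the same $B$.

Now take a smaller $\delta$, for which $M>2B+1$. Let $r$ be a multiple of $\delta/2$ with $t-r\in[\delta/2,\delta]$. We have
$$D(x,0;y,t)=\sup_z\big[D(x,0;z,r)+d^\circ(z,r;y,t)\big].$$
Comparison with $z=y$ shows that $d^\circ$ may be replaced here by $d^\circ\vee(-M)$. This function is asymptotically equicontinuous, by (a), (c) and Fact 4.1. That gives equicontinuity in $(y,t)$. Decomposing at time $\delta$ instead gives equicontinuity in $x$. ∎

### 4.3 Proof of Proposition 4.2

Fix points $(y_i,s_i)_{i\le k}$ and a bounded Lipschitz function $\phi$ on $\mathbb R^k$. For a bounded function $g$ of period one, put
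$$V_i(g)=\sup_x\,[g(x)+D(x,0;y_i,s_i)],\qquad\Phi(g)=\mathbf E\,\phi(V(g)).$$
Let $\Phi$ refer to the Poisson model with parameter $m$, and $\Phi'$ to either model with parameter $m'$. We let $m$ and $m'$ tend to infinity independently.

Let $h_0$ be the rescaled stationary profile of Lemma 2.4, with $q=0$ and $h_0(0)=0$. Its number of up-steps is $m(1+o(1))$ in probability. By Donsker's theorem for empirical processes, $h_0$ converges uniformly, in law, to $\sqrt2$ times a Brownian bridge. We denote this limit by $\mathcal B$. We shall prove that
$$\mathbf E\,|\Phi(h_0)-\Phi'(h_0)|\to0. \tag{4.4}$$

**Replacing one slab.** Divide $[0,\max s_i]$ into intervals of lengths in $[\delta/2,\delta]$, with the $s_i$ among the endpoints. Consider the hybrid evolutions which use the first model up to one of these endpoints and the second model afterwards. Two consecutive hybrids differ only on one interval $[r,r']$.

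Condition on $h_0$ and on the environments outside this interval. If $s_i\le r$, then $V_i$ is determined. Otherwise
$$V_i=\sup_{x,y}\,[h(x)+d^\circ(x,r;y,r')+G_i(y)]. \tag{4.5}$$
Here $h$ is the profile at time $r$ in the first model, and $G_i=D(\cdot,r';y_i,s_i)$ is computed in the second. By stationarity, $h-h(0)$ has the law of $h_0$, and it is independent of the $G_i$. In particular, it is likely that
$$\sup h-\inf h\le M/2,\qquad|h(x)-h(y)|\le\kappa\ \text{ whenever }|x-y|\le\eta. \tag{4.6}$$

**Finding a place to cut.** Fix $8k+1$ disjoint closed arcs of the circle, not depending on $\delta$. Put $F_i=h+G_i$. Call an arc *$i$-high* if the supremum of $F_i$ over it is at least $\sup F_i-4\kappa$. We claim that it is likely that at most eight arcs are $i$-high.

To see this, take nine arcs $A_0,\dots,A_8$, on none of which $G_i$ is identically $-\infty$. For $1\le j\le8$, choose a Lipschitz function $\chi_j$ equal to $1$ on $A_j$ and to $0$ on the other eight arcs. The functions $\chi_j-\chi_j(0)$ are linearly independent elements of the Cameron–Martin space of $\mathcal B$. Up to an additive constant we can therefore write
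$$\mathcal B=\sum_j\xi_j\chi_j+\mathcal B',$$
where $\xi$ is a non-degenerate Gaussian vector independent of $\mathcal B'$.

The difference $\sup_{A_j}(\mathcal B+G_i)-\sup_{A_0}(\mathcal B+G_i)$ is then $\xi_j$ plus a function of $\mathcal B'$ and $G_i$. All eight differences lie in $[-5\kappa,5\kappa]$ with probability at most $C\kappa^8=o(\delta)$, uniformly in $G_i$. Since $h-h(0)$ converges to $\mathcal B$, the claim follows.

It is thus likely that some arc is not $i$-high for any $i$. Let $c\in[0,1)$ be the midpoint of the first such arc.

**Cutting.** Assume that $c$ exists and that (4.6) holds. These conditions, and the value of $c$, are independent of the environment in the slab. Assume also the events of Lemma 4.3 for this $c$.

Taking $x=y$ in (4.5) gives $V_i\ge\sup F_i-\kappa$. A pair $(x,y)$ with $d^\circ\le-M$ contributes at most $\sup F_i-M/2$, even if $d^\circ$ is raised to $-M$. Any other pair has $|x-y|<\eta$ and contributes at most $F_i(y)+2\kappa$. So pairs with $y$ in the chosen arc play no role. By periodicity and Lemma 4.3(c), for small $\delta$,
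$$V_i=\sup\big\{h(x)+d(x,r;y,r')\vee(-M)+G_i(y):\ |x-y|\le\eta,\ \ c+3\eta\le y\le c+1-3\eta\big\}.$$

This is a $1$-Lipschitz function of the *planar* field $d$ on a compact set. By Fact 4.1, that field has the same limit in both models. The conditional expectations of $\phi(V)$ for the two hybrids thus differ by $o(\delta)$ in $L^1$, as $m,m'\to\infty$. Summing over the $O(1/\delta)$ intervals and letting $\delta\to0$ proves (4.4).

**Changing the initial condition.** Let $g$ be continuous and periodic with $g(0)=0$. The functions $\Phi$ and $\Phi'$ are uniformly Lipschitz for the uniform norm. Moreover, $h_0$ lies in any given neighbourhood of $g$ with probability bounded away from zero. So (4.4) implies $\Phi(g)-\Phi'(g)\to0$.

Finally take $g(x)=-b\operatorname{dist}(x,\mathbb Z)$. By Lemma 4.4, $V_i(g)-D(0,0;y_i,s_i)\to0$ in probability when first $m\to\infty$ and then $b\to\infty$. The laws of $(D(0,0;y_i,s_i))_i$ in the two models therefore become arbitrarily close as $m,m'\to\infty$. They are tight, so they converge to a common limit. ∎

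## 5. Proof of Theorems 1.1, 1.2 and 1.3

We first treat the stairs process, whose parameters may now vary.

**Proposition 5.1.** *Let $m=\sqrt{\theta\ell}\to\infty$ and $R\to\infty$, with $R^2=m$ or $R^2=o(m)$. Write $\mathfrak h=\mathcal H$ in the first case and $\mathfrak h=\mathcal L(0,0;\cdot,\cdot)$ in the second. Fix $(y,s)$ and a number $r$ which is not an atom of $\mathfrak h(y,s)$. Suppose that $t$ and $x$ satisfy, with $n=\lfloor2R^3s\rfloor$,*
$$a:=m(t/\ell-n)=\frac n2+R^2y+o(R),\qquad b:=m(n-x)=\frac n2-R^2y-Rr+o(R). \tag{5.1}$$
*Then $\mathbf 1\{\sigma(x)\le t\}$ converges in law to $\mathbf 1\{\mathfrak h(y,s)\ge r\}$. This holds jointly for finitely many triples $(y,s,r)$.*

*Proof.* Let $(y',s')$ be the point $(a,b)$ in the coordinates of Section 4. We have $a+b=n-Rr+o(R)$. Using (2.4) with $n+k$ in place of $n$, we find
$$\sigma(x)\le t\iff\max_{k\in\mathbb Z}\Big[d^\circ(0,0;y'-k,s')-\frac k{\sqrt m}\Big]\ge\frac R{\sqrt m}\,(r+o(1)). \tag{5.2}$$

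If $R^2=m$, then $(y',s')\to(y,s)$. By Lemma 4.4, the maximum in (5.2) equals $D(0,0;y,s)+o(1)$ in probability. Proposition 4.2 concludes the proof in this case.

If $R^2=o(m)$, then $(y',s')\to(0,0)$ and the right-hand side of (5.2) tends to zero. Apply Lemma 4.3 to the interval $[0,\delta]$, with $c=-1/2$. By (a), the terms with $k\ne0$ are at most $-|k|(M-1)$, so they cannot satisfy (5.2). By (c), we may replace $d^\circ$ by $d$ in the term $k=0$.

As $\delta$ is arbitrary, the following holds with probability tending to one: $\sigma(x)\le t$ if and only if the planar Poisson process has an increasing sequence of $n$ points between $(0,0)$ and $(a,b)$. Now apply Fact 4.1 with $R^2$ in place of $m$. ∎

*Proof of Theorems 1.1 and 1.2.* Let $j=\lceil\alpha N\rceil$, $t=t_R(y,s)$ and $x=x_R(y,s)+rR/m$. Then (5.1) holds without error terms, and
$$\{h_{N,R}(y,s)\ge r\}=\{T_j(x)\le t\}.$$
We have $x=O(R^3)$, $R^2=O(\sqrt L)$ and $m/\ell=O(L^{-1/2})$. Proposition 3.1 gives
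$$\frac m{\ell R}\,\mathbf E|T_j(x)-\sigma(x)|\le C\big(R^2L^{-1/2-1/25}+L^{-1/4}\big)\to0 .$$
Hence, with probability tending to one, the event $\{T_j(x)\le t\}$ lies between two events $\{\sigma(x)\le t_\pm\}$, where $t_\pm=t+o(R\ell/m)$. Both $t_+$ and $t_-$ satisfy (5.1), and Proposition 5.1 finishes the proof. ∎

We shall use the standard monotone coupling (see [5, 15]), in which particles of equal rank in two systems reproduce simultaneously. Suppose that one system is to the left of an $N$-BRW, rank by rank, and that its displacements are no larger. Then it stays to the left, whichever particle it removes at each birth.

*Proof of Theorem 1.3.* At time $T_N(x)$ all particles are in $[x,\infty)$. At time $T_1(x)$ all are in $(-\infty,x+1]$. Restarting at these times and using the monotone coupling, we get almost surely
$$\frac x{\mathbf ET_N(x)}\le\liminf_{t\to\infty}\frac{X_N(t)}t\le\limsup_{t\to\infty}\frac{X_1(t)}t\le\frac{x+1}{\mathbf ET_1(x)}.$$
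A Yule process reaches size $N$ in mean time at most $\ell+1$, so $\mathbf ET_N(x)\le\mathbf ET_1(x)+\ell+1$. Letting $x\to\infty$ shows that $v_N$ exists. The same inequalities give
$$\frac x{v_N}\le\mathbf ET_N(x)\le\frac{x+1}{v_N}+\ell+1 .$$

Take $x=L^2$ and compare with Propositions 2.5 and 3.1. We obtain $1/v_N=1/v^*+O(L^{-1/25})$, which is the first formula. The second follows from $I_1(z)/I_0(z)=1-1/(2z)+O(z^{-2})$ and $\ell=L+\gamma_E-1+O(1/N)$. ∎

## 6. Ancestral lines and other displacement laws

### 6.1 A rough comparison

In this subsection the displacement law on $(0,1]$ is arbitrary, and the total mutation rate is a constant. As in Section 3.1, clones grow as Yule processes regardless of removals.

Put $K=10\log L$ and $j_0=\lceil NL^{-3}\rceil$. Call a clone *young* if its age is less than $\ell-K$. Set $X_1(t)=0$ for $t<0$.

**Lemma 6.1.** *With probability tending to one, the following holds for all $t\le L^2$. The young clones have at most $NL^{-4}$ members in total. No mutant has been born to a parent of rank less than $j_0$, or to a parent in a young clone. For all $j\ge j_0$,*
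$$X_1(t-\ell-K)\le X_j(t)\le X_1(t-\ell+K). \tag{6.1}$$

*Proof.* The mean number of mutants born up to time $L^2$ is $O(L^2)$. Since $Y(t)$ is geometric with mean $e^t$,
$$\mathbf P\big(Y(\ell-K)>NL^{-7}\big)+\mathbf P\big(Y(\ell+K)<N\big)=O(L^{-3}).$$
So with probability tending to one there are at most $L^3$ clones, and neither event occurs for any of them.

This gives the bound on the young clones, and with it the upper bound in (6.1). The lower bound holds because every clone of age $\ell+K$ has at least $N$ members. As long as these properties hold, mutants of the two excluded kinds are born at rate $O(L^{-3})$. ∎

### 6.2 Proof of Theorem 1.4

**Embedding the ancestors.** Let $\zeta$ be the first time at which a property in Lemma 6.1 fails, or $L^2$ if that is earlier. Put
$$\ell'=\ell-3K,\qquad m'=\sqrt{\theta\ell'},\qquad g(t)=X_1((t-2K)-).$$
Call a mutant born at time $t\le\zeta$ a *contender* if its position exceeds $g(t)$ and its parent has rank at least $j_0$.

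By (6.1), such a parent is at a position at most $g(t-\ell')$. For the same reason $g(t)\le X_1(t-)\le g(t-\ell')+1$ for $t\le\zeta$. Lemma 2.2 therefore embeds the contenders in a periodic Poisson process of intensity $\theta$ and period $(\ell',1)$.

Let $t=t_R(y,s)$ and $n=\lfloor2R^3s\rfloor$. Let $(t_k,y_k)_{k\le n'}$ be the birth times and positions of the mutants on the chosen ancestral line, and put $t_{n'+1}=t$.

With probability tending to one, $\zeta=L^2$, and the chosen particle has rank at least $j_0$ and is not in a young clone. Then $t_{k+1}\ge t_k+\ell-K$ for all $k\le n'$. By (6.1),
$$y_k\ge X_1(t_{k+1}-\ell-K)\ge X_1(t_k-2K).$$
Distinct clones have distinct positions, so all these mutants are contenders. Through (2.6), with parameters $(\ell',m')$, they give an increasing sequence of Poisson points $p_k=(a_k,b_k)$ between $(0,0)$ and $(m'(t/\ell'-n'),\,m'(n'-y_{n'}))$.

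**The sequence is nearly optimal.** Write $y_{n'}=x_R(y,s)+hR/m$. The variables $h_{N,R}(y,s)$ are monotone in $\alpha$ and have the same limit law for every $\alpha$. Hence $h-h_{N,R}(y,s)\to0$ in probability. Since $KR^3/m=o(R)$, we have
$$a:=m'(t/\ell'-n)=\frac n2+R^2y+o(R),\qquad b:=m'(n-y_{n'})=\frac n2-R^2y-Rh+o(R).$$

We apply Lemma 4.3(a) as in the proof of Proposition 5.1. It shows that, with probability tending to one, $n'=n$ and the sequence stays in a strip where the environment may be taken to be planar.

From now on, $d$ and the coordinates refer to this planar environment, with $R^2$ in place of $m$. Let $\gamma$ be the polygonal curve from $(0,0)$ through the $p_k$ to $(a,b)$. Its endpoint tends to $(y,s)$, and its weight is $(n-a-b)/R=h+o(1)$. Thus
$$h\le d(0,0;y,s)+o(1).$$
Both sides have the same limit law, by Theorem 1.2 and Fact 4.1. Their difference therefore tends to zero in probability.

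**Convergence.** By Skorokhod's representation, we may assume that these convergences and $d\to\mathcal L$ hold almost surely. Let $\pi$ be the geodesic of $\mathcal L$ from $(0,0)$ to $(y,s)$.

Suppose that, along a subsequence, $\gamma$ contains a point at horizontal distance exactly $\epsilon>0$ from $\pi$. We may assume that this point converges to some $(z,r)$. If $0<r<s$, then
$$\mathcal L(0,0;z,r)+\mathcal L(z,r;y,s)\ge\mathcal L(0,0;y,s),$$
which contradicts the uniqueness of $\pi$. If $r=0$ or $r=s$, then (4.2) with $\delta\to0$ shows that the weight of the short part of $\gamma$ tends to $-\infty$. The weight of the other part is bounded above, so this is again a contradiction. Hence $\gamma\to\pi$ uniformly.

By (4.2), the weights of the parts of $\gamma$ before and after $p_k$ are bounded above, uniformly in $k$. Their sum is bounded, so each of them is bounded. This means that $a_k+b_k=k+O(R)$. Consequently $p_k$ has time coordinate $k/(2R^3)+o(1)$, and its space coordinate is
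$$\frac{a_k-k/2}{R^2}+o(1)=\Gamma_{y,s}\Big(\frac k{2R^3}\Big)+o(1).$$
Therefore $\Gamma_{y,s}\to\pi$. The same Poisson process serves for all points $(y,s)$, which gives the joint convergence. ∎

### 6.3 Proof of Theorem 1.5

(a) Let $S^\lambda$ be defined by (2.1), with spacing $\lambda$, from the birth times and displacements of the mutants. By (6.1) and induction over the births, $S^{\ell+K}\le X_1\le S^{\ell-K}$ up to time $L^2$. Hence, for $j\ge j_0$,
$$S^{\ell+K}(t-\ell-K)\le X_j(t)\le S^{\ell-K}(t-\ell+K).$$

Let $t=t_R(y,s)$ and $x=x_R(y,s)+rR/m$. Since $t<(n+1)(\ell-K)$, the sums defining the two bounds have at most $n$ terms. Since $x\ge n-CR^3/m$, such a sum can reach $x$ only if all its terms are at least $1-CR^3/m$. On that range, the intensity of the displacements lies between $\theta_\pm=\theta(1\pm CR^3/m)$.

With probability tending to one, the event $\{X_j(t)\ge x\}$ therefore lies between the events $\{\sigma(x)\le t\}$ for two stairs processes with parameters $(\theta_\pm,\ell\mp K)$. This holds simultaneously for finitely many triples $(y,s,r)$. The change of parameters alters the quantities in (5.1) by $O(R^3(R^3+K)/m)=o(R)$. So Proposition 5.1 applies to both processes.

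(b) Take $N_1$ large and $c_1=1$. Put
$$N_{k+1}=2^{N_k},\qquad c_{k+1}=c_k(1+1/N_k),\qquad w_k=\log^4N_k,$$
and define
$$\Lambda=\delta_0+\sum_{k\ge1}\frac{c_k}{N_k}\,\mathrm{Unif}(0,w_k).$$
The $c_k$ are bounded, and the tail estimate follows.

Let $N=N_k$, and rescale time and space as in the statement. Each particle then has three kinds of children:

- at rate $1$, children displaced by at most $w_{k-1}/w_k\le L^{-3}$;
- at rate $1/N$, mutants displaced uniformly in $(0,1)$;
- at rate $O(2^{-N})$, children coming from the later terms of $\Lambda$.

With probability tending to one, no birth of the third kind occurs before time $L^2$, so we may discard them. Write each position as $A+B$, where $A$ is the sum of the mutant displacements along the ancestral line.

The expected number of ancestral lines with $i$ births by time $L^2$ is at most $N(2L^2)^i/i!$. This tends to zero for $i=\lceil10L^2\rceil$. Hence $0\le B\le C/L=o(R/m)$ for all particles, with probability tending to one.

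By the monotone coupling, the process of the positions $A+B$ dominates the $N$-BRW of Section 1.1 with $\theta=1$. The process of the values $A$ has the births of that $N$-BRW and a different removal rule, so it is dominated by it. These two bounds give the same limits for the finite-dimensional distributions. ∎
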